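\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathcal{R}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\spn}{\mathsf{span}}
\newcommand{\opt}{\mathsf{OPT}}

\title{Busy Time Scheduling of Interval Jobs:\\ The Approximation Threshold is $7/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A server consumes energy, or incurs rent, for as long as it runs at least one job. In the busy time problem we are given jobs that occupy fixed time intervals, and machines that can each run $g$ jobs at once. The goal is to assign the jobs to machines so that the total time for which machines are busy is as small as possible. The problem has been known since 2003 to be NP-hard and $2$-approximable. An approximation scheme was recently found for constant $g$, but for general $g$ neither bound has been improved.

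In this work, we determine the approximability of the problem. For every $\eps>0$, we give a deterministic polynomial-time $(7/5+\eps)$-approximation algorithm, and we prove that a ratio of $7/5-\eps$ is NP-hard to achieve. The algorithm is based on the decomposition of usage time into leading and non-leading intervals, which Murhekar, Arbour, Mai, and Rao used to analyze online packing rules. We apply this decomposition to an optimal schedule instead.
\end{abstract}

\section{Introduction}
Interval scheduling is a basic problem in combinatorial optimization. Each job occupies a given interval of time and must be assigned to a single machine. In the \emph{busy time problem} \cite{WZ,Flammini}, a machine can run up to $g$ jobs simultaneously, and it is \emph{busy} whenever it runs at least one. Any number of machines may be used, and the objective is to minimize the sum of their busy times. This is the offline, equal-size case of MinUsageTime Dynamic Bin Packing \cite{LTC}. It arose independently in two areas.

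\paragraph{Energy and rental cost in the cloud.} A host can be powered down, and a rented server can be returned, only when it is empty. If reservations for virtual machines of a standard size are known in advance, then the cheapest placement without migration is a schedule of minimum busy time \cite{CKM,Buchbinder}.

\paragraph{Optical line systems.} A fiber carries $g$ wavelengths, and a demand needs one wavelength along a segment of a line. Reading position on the line as time, the total length of fiber needed to serve all demands is the total busy time \cite{WZ,AB,KR}.

\medskip
Winkler and Zhang \cite{WZ} proved that the problem is NP-hard, already for $g=2$. Alicherry and Bhatia \cite{AB} and Kumar and Rudra \cite{KR} gave algorithms with approximation ratio $2$; see \cite{CKM} for an account in the language of scheduling. Better ratios were later obtained for special families of intervals, such as cliques and laminar families \cite{KSST,Mertzios}. Buchbinder et al.\ \cite{Buchbinder} obtained a ratio close to $1$ when the average number of busy machines is much larger than $\log\mu$, where $\mu$ is the ratio of the longest to the shortest job length. Very recently, Chen \cite{Chen} gave a polynomial-time approximation scheme (PTAS) for every fixed $g$.

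\paragraph{Arbitrary parallelism.} When $g$ is part of the input, the best known ratio has remained $2$ (see, e.g., \cite{LKT}). To our knowledge no hardness of approximation was known, so the best achievable ratio could have been anywhere between $1$ and $2$.

\subsection{Our Contributions}
We show that the threshold is $7/5$. Table~\ref{tab:results} compares our bounds with earlier ones.

\begin{itemize}[leftmargin=*]
\item We give a deterministic $(7/5+\eps)$-approximation algorithm (Theorem~\ref{thm:main}). For fixed $\eps$ it runs in polynomial time, with an exponent independent of $g$.

Our starting point is the analysis of online vector packing by Murhekar, Arbour, Mai, and Rao \cite{MAMR}. They single out one open bin at each time, the \emph{leader}. The leading intervals partition the span, and the remaining usage time is accounted for separately. For First Fit, following Ren et al.\ \cite{RTLC}, this role is played by the oldest open bin, and the remaining time is analyzed through minimal interval covers. We decompose an optimal schedule in this way, and use minimal covers to give each leader a sequence of \emph{deputies}. Joining every other deputy to its leader yields two simplified schedules, and joining none yields a third. Each of the three can be matched by dynamic programming, and a weighted average of them uses at most $7/5$ times as many machines as the optimum at every time.

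\item We prove that approximating the problem within $7/5-\eps$ is NP-hard (Theorem~\ref{thm:hard}). As in the lower bounds of \cite{MAMR}, the instance has long jobs that keep open any machine that receives one. In our instance, keeping all of them on one machine is cheap only if a given hypergraph has a small vertex cover.

\item As an ingredient, we compute schedules whose cost is at most $(1+\eps)$ times the volume of the jobs plus $O_\eps(1)$ times their span (Theorem~\ref{thm:vol}). Unlike the additive term in \cite{Buchbinder}, ours does not depend on $\mu$.
\end{itemize}

\begin{table}[t]
\centering
\begin{tabular}{|l||l|l|}\hline
\textbf{Setting} & \textbf{Lower Bound} & \textbf{Upper Bound}\\\hline\hline
Fixed $g\ge2$ & NP-hard for $g=2$ \cite{WZ} & $1+\eps$ \cite{Chen}\\\hline
Arbitrary $g$, earlier work & NP-hard \cite{WZ} & $2$ \cite{AB,KR}\\\hline
Arbitrary $g$, this work & $7/5-\eps$ (Thm.~\ref{thm:hard}) & $7/5+\eps$ (Thm.~\ref{thm:main})\\\hline
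\end{tabular}
\caption{Polynomial-time approximability of the busy time problem for interval jobs.}\label{tab:results}
\end{table}

\subsection{Further Related Work}
For jobs of different sizes, Khandekar et al.\ \cite{KSST} gave a $5$-approximation and Ren and Tang \cite{RT} a $4$-approximation. That version is hard to approximate because sizes can encode Subset Sum \cite{KSST}, an argument that is unavailable for equal sizes. For equal-size jobs that can be moved within time windows, Chang, Khuller, and Mukherjee \cite{CKM} gave a $3$-approximation. Online versions are studied in \cite{LTC,RTLC,AV,Buchbinder,MAMR}.

We use several standard tools. Section~\ref{sec:main} chooses a threshold by averaging, as in the shifting technique \cite{HM}. Section~\ref{sec:vol} reduces to laminar instances, which are known to be easy \cite{KSST}. Section~\ref{sec:fill} approximates the load of a clique of jobs by linear grouping \cite{FL}, as is done for unsplittable flow on a path \cite{BCES}. Its dynamic program over logarithmically many length scales is in the spirit of \cite{Batra}.

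\paragraph{Organization.} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} derives the $(7/5+\eps)$-approximation from two results, which are proved in Sections~\ref{sec:vol} and~\ref{sec:few}. Section~\ref{sec:hard} proves the matching lower bound, and Section~\ref{sec:conclusion} concludes.

\section{Notation and Preliminaries}\label{sec:prelim}
We write $\ell(I)$ for the total length of a finite union of intervals $I$.

\subsection{Problem Definition}
\paragraph{Problem Instance.} The input is a positive integer $g$ and a set $\R$ of $n$ jobs. Job $r$ is \emph{active} in a nonempty interval $I(r)=[a(r),e(r))$ with rational endpoints. For $S\subseteq\R$, let $\load(S,t)$ be the number of jobs of $S$ active at time $t$, and let
\[
\spn(S)=\ell\Big(\bigcup_{r\in S}I(r)\Big),\qquad \vol(S)=\frac1g\sum_{r\in S}\ell(I(r)).
\]
We say that $S$ has load at most $x$ if $\load(S,t)\le x$ for all $t$.

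\paragraph{Problem Objective.} A \emph{schedule} partitions $\R$ into sets of load at most $g$, one per machine. Its cost is the sum of the spans of these sets. Equivalently, the cost is $\int m(t)\,dt$, where $m(t)$ is the number of machines busy at time $t$. The minimum cost is denoted by $\opt$. Jobs are never moved between machines, either by the algorithm or in the optimum.

The endpoints of the jobs divide time into \emph{slots}, in each of which the set of active jobs is constant. We add one empty slot at each end. The following facts are standard, and are proved in Appendix~\ref{app:basic}.

\begin{proposition}\label{prop:basic}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $E$ be a set of slots and $t$ a time. There are at most two slots of $E$ such that every job active both at $t$ and in some slot of $E$ is active in one of them.
\item Let $S'\subseteq S$. If each job of $S'$ is active at some time $t$ with $\load(S,t)\le x$, then $S'$ has load at most $2x$.
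\item A family of intervals with at most $h$ through any point splits into $h$ families of disjoint intervals. In particular, jobs of load at most $hg$ fit on $h$ machines.
\end{enumerate}
\end{proposition}

\subsection{Lower Bounds on the Optimum Cost}
Every schedule satisfies $m(t)\ge\lceil\load(\R,t)/g\rceil$. Integrating, its cost is at least $\vol(\R)$ and at least $\spn(\R)$. For the same reason, for every $H>0$,
\begin{equation}\label{eq:markov}
\ell(\{t:\load(\R,t)>Hg\})\le\opt/H .
\end{equation}

\subsection{Relaxed Schedules}
It will be useful to treat two machines as one. A \emph{relaxed schedule} assigns jobs to \emph{bins}. Each bin $i$ has a \emph{level} $\lambda_i(t)\in\{0,1,2\}$, constant on each slot, such that:
\begin{enumerate}[label=(R\arabic*)]
\item at every time $t$, at most $g\lambda_i(t)$ jobs of bin $i$ are active;
\item $\lambda_i$ is nondecreasing on $I(r)$ for every job $r$ in bin $i$.
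\end{enumerate}
Its cost is $\int\sum_i\lambda_i(t)\,dt$. Note that (R2) can be checked on pairs of adjacent slots.

\begin{lemma}\label{lem:relaxed}
A relaxed schedule can be converted in polynomial time into a schedule of no greater cost.
\end{lemma}
\begin{proof}
Give bin $i$ two machines and process its jobs in order of arrival. Put job $r$ on the first machine if that machine has room at time $a(r)$, and on the second otherwise. By (R1) this is feasible. If $r$ goes to the second machine, then $\lambda_i(a(r))=2$, and so $\lambda_i=2$ throughout $I(r)$ by (R2). Hence at most $\lambda_i(t)$ of the two machines are busy at time $t$.
\end{proof}

\section{Upper Bound on the Approximation Ratio}\label{sec:main}
Our first main result is the following.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, the busy time problem has a deterministic polynomial-time $(7/5+\eps)$-approximation algorithm.
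\end{theorem}

The algorithm combines two procedures, one for high load and one for low load.

\begin{theorem}\label{thm:vol}
For every fixed $\eps\in(0,1]$ there is a constant $K(\eps)$ such that any set $S$ of jobs can be scheduled in polynomial time at cost at most $(1+\eps)\vol(S)+K(\eps)\spn(S)$.
\end{theorem}

\begin{theorem}\label{thm:few}
For every fixed $\eps\in(0,1]$ and integer $M$ there is a polynomial-time algorithm that schedules any given set of jobs, with the following guarantee. If the jobs have a schedule of cost $C$ with at most $M$ machines busy at any time, then the output costs at most $(7/5+\eps)C$.
\end{theorem}

We now derive Theorem~\ref{thm:main} from them. Assume that $1/\eps$ is an integer. Let $L(t)=\load(\R,t)/g$, and let $m^*(t)\ge L(t)$ be the number of busy machines in an optimal schedule. Define $H_1=\lceil K(\eps)/\eps\rceil$ and $H_{j+1}=6H_j/\eps^2$. For some $j\le1/\eps$, the values $H=H_j$ and $H'=H_{j+1}$ satisfy
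\begin{equation}\label{eq:band}
\int_{H<L\le H'}m^*(t)\,dt\le\eps\,\opt .
\end{equation}
The algorithm tries every such $j$ and keeps the best result. Call a job \emph{low} if it is active at some time with $L(t)\le H$, and \emph{high} otherwise. We schedule the high jobs by Theorem~\ref{thm:vol}, and the low jobs by Theorem~\ref{thm:few} with $M=6H/\eps$.

High jobs are active only when $L(t)>H$. By \eqref{eq:markov}, their schedule costs at most
\begin{equation}\label{eq:high}
(1+\eps)\int_{L>H}m^*(t)\,dt+\eps\,\opt .
\end{equation}

\begin{claim}\label{clm:low}
The low jobs have a schedule with $m(t)\le\min\{(1+\eps)m^*(t),M\}$ for all $t$.
\end{claim}
\begin{proof}
Let $U=\{t:m^*(t)>2H/\eps\}$. Start from the optimal schedule, delete the high jobs, and move the low jobs contained in $U$ to $2H$ new machines. They fit by Proposition~\ref{prop:basic}(ii) and (iii). For $t\notin U$ we have $m(t)\le m^*(t)\le M$. For $t\in U$ we have $m(t)\le m^*(t)+2H\le(1+\eps)m^*(t)$. Moreover, every job that was not moved is active at some time outside $U$. By Proposition~\ref{prop:basic}(i), those active at $t$ lie on at most $4H/\eps$ machines. Hence $m(t)\le4H/\eps+2H\le M$.
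\end{proof}

Since $M=\eps H'$, inequalities \eqref{eq:markov} and \eqref{eq:band} show that the schedule of Claim~\ref{clm:low} has cost
\[
C\le(1+\eps)\int_{L\le H'}m^*(t)\,dt+\eps\,\opt\le\int_{L\le H}m^*(t)\,dt+3\eps\,\opt .
\]
Adding $(7/5+\eps)C$ to \eqref{eq:high} gives at most $(7/5+O(\eps))\opt$. Theorem~\ref{thm:main} follows by rescaling $\eps$.

\section{Upper Bound in Terms of Volume and Span}\label{sec:vol}
In this section we prove Theorem~\ref{thm:vol}. A family of intervals is \emph{laminar} if any two members are disjoint or one contains the other.

\begin{claim}\label{clm:laminar}
One can compute intervals $\hat I(r)\supseteq I(r)$ with $\ell(\hat I(r))\le(1+\eps)\ell(I(r))$, and a partition of $S$ into a constant number $K(\eps)$ of families, such that the intervals $\hat I(r)$ in each family are laminar.
\end{claim}
\begin{proof}
Let $q\ge3/\eps$ be a power of two, let $\Lambda=4q=2^b$, and let $u_k=2^k/q$ for $k\in\mathbb Z$. A job has \emph{scale} $k$ if its length lies in $[2^k,2^{k+1})$. For such a job $r$, put
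\[
x=\lfloor a(r)/u_k\rfloor-1,\qquad y=\lceil e(r)/u_k\rceil-x,\qquad x_0=x\bmod\Lambda,\qquad\theta=\frac{x_0}{\Lambda-1}\in[0,1].
\]
Let $\hat I(r)=[(x+\theta)u_k,(x+y+\theta)u_k)$. This interval contains $I(r)$. Its length is $yu_k\le\ell(I(r))+3u_k$, which gives both the length bound and $y\le\Lambda$. Partition the jobs according to the triple $(k\bmod b,x_0,y)$. There are at most $b\Lambda^2$ families.

Fix a family, and consider the grids $\Gamma_k=(\theta+\mathbb Z)u_k$. Since $\Lambda\theta=\theta+x_0$, we have
\[
\Gamma_{k+b}=(\theta+x_0+\Lambda\mathbb Z)u_k\subseteq\Gamma_k .
\]
An interval of scale $k$ therefore starts at a point of $\Gamma_{k+b}$ and ends no later than the next point of this grid. Hence two intervals of scale $k$ are equal or disjoint. An interval of larger scale has both endpoints in $\Gamma_{k+b}$, so it either contains a given interval of scale $k$ or is disjoint from it.
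\end{proof}

We schedule each family $F$ on its own machines. Order $F$ by nonincreasing $\ell(\hat I(r))$. Let the \emph{depth} of $r$ be the number of earlier jobs $r'$ with $\hat I(r')\supseteq\hat I(r)$, and put a job of depth $j$ on machine $\lfloor j/g\rfloor$. If $p$ of the intervals $\hat I(r)$ contain a time $t$, then by laminarity their depths are $0,1,\dots,p-1$. So the schedule is feasible, and at most $1+p/g$ machines are busy at $t$. Integrating over the times at which a job is active, the cost for $F$ is at most $\spn(S)+(1+\eps)\vol(F)$. Summing over the families proves Theorem~\ref{thm:vol}.

We record a consequence for later use.

\begin{lemma}\label{lem:rest}
There is an absolute constant $c\ge1$ such that any set $S$ of jobs can be split in polynomial time into a set of load at most $g$, and a set that is scheduled at cost at most $c\cdot\vol(S)$.
\end{lemma}
\begin{proof}
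The jobs active at some time with $\load(S,t)\le g/2$ have load at most $g$ by Proposition~\ref{prop:basic}(ii). The other jobs have span at most $2\vol(S)$. Apply Theorem~\ref{thm:vol} to them with $\eps=1$, and take $c=2+2K(1)$.
\end{proof}

\section{Upper Bound with Boundedly Many Busy Machines}\label{sec:few}
In this section we prove Theorem~\ref{thm:few}. We work with relaxed schedules on $N=M+1$ bins, and set $\delta=\eps/(8cN)$.

The algorithm fixes the assignment exactly in certain slots, and approximates it between them. The approximation leaves out a few jobs, and so it needs one machine's worth of spare capacity (Section~\ref{sec:fill}). We use leading intervals to choose the slots so that this capacity is cheap (Section~\ref{sec:leaders}). We then show that suitable exact assignments can be listed in polynomial time (Section~\ref{sec:list}).

\subsection{Scheduling Between Two Cuts}\label{sec:fill}
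A \emph{cut} consists of a slot, a level for each bin in that slot, and an assignment of the jobs active in it that satisfies (R1). Consider two cuts, in slots $s<s'$, that agree on their common jobs. The time strictly between $s$ and $s'$ is the \emph{stretch} $G$. A job active in $G$ is \emph{pinned} if it is active in $s$ or $s'$. Otherwise it is contained in $G$, and is called \emph{inner}.

A \emph{completion} chooses levels on $G$ and assigns some inner jobs to bins, so that (R1) and (R2) hold on $s\cup G\cup s'$. It also gives an ordinary schedule of the remaining inner jobs on new machines. Its cost is $\int_G\sum_i\lambda_i(t)\,dt$ plus the cost of that schedule.

A \emph{witness} chooses levels on $G$ and assigns all inner jobs to bins, so that (R2) holds on $s\cup G\cup s'$. It also names a \emph{reserve} bin $i^*$, whose level is constant and positive on $G$. Writing $\kappa_{i^*}=g(\lambda_{i^*}-1)$ and $\kappa_i=g\lambda_i$ for $i\ne i^*$, we require for all $i$ and all $t\in G$ that:
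\begin{enumerate}[label=(W\arabic*)]
\item at most $\kappa_i(t)$ pinned jobs of bin $i$ are active at $t$;
\item at most $\kappa_i(t)+\delta g$ jobs of bin $i$ are active at $t$.
\end{enumerate}
The cost of the witness is $\int_G\sum_i\lambda_i(t)\,dt$.

\begin{lemma}\label{lem:fill}
There is a polynomial-time algorithm that, given two cuts, returns a completion or fails. If a witness of cost $B$ exists, it returns a completion of cost at most $B+\eps\,\ell(G)$.
\end{lemma}

The proof uses the following claim, whose proof is in Appendix~\ref{app:clique}.

\begin{claim}\label{clm:clique}
Let $S$ be a set of jobs that are all active at a common time. One can list in polynomial time $O_{N,\delta}(1)$ partial assignments of $S$ to the bins, called \emph{candidates}, with the following property. For every partial assignment $\phi$ of $S$, some candidate puts no more load than $\phi$ on any bin at any time, and leaves out at most $\delta|S|/2$ more jobs than $\phi$.
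\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:fill}]
If $G$ is empty, we only need to check (R2). Otherwise, leave out the inner jobs shorter than $\delta\ell(G)/n$, whose volume is at most $\delta\ell(G)$. Put each other inner job $r$ into the \emph{class} $(k,p)$, where $\ell(I(r))\in[2^k,2^{k+1})$ and $p$ is the first multiple of $2^k$ in $I(r)$. The jobs of this class are all active at $p$, and their union is an interval inside $(p-2^k,p+2^{k+1})$. There are $O(\log(n/\delta))$ values of $k$, so each slot meets $O(\log(n/\delta))$ classes.

The algorithm chooses a reserve bin with a constant positive level, levels for the other bins, and one candidate per class. It requires that (R2) holds and that each bin $i$ has at most $\kappa_i(t)$ active jobs at each $t\in G$. Subject to this, it minimizes
\begin{equation}\label{eq:dp}
\int_G\sum_i\lambda_i(t)\,dt+c\cdot\vol(Z),
\end{equation}
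where $Z$ is the set of inner jobs left out. This is done by dynamic programming over the slots. A state holds the levels in the current slot and the candidates of the classes that meet it. There are $2^{O_{N,\delta}(\log n)}$ states, which is polynomial, and every constraint involves one slot or two adjacent slots.

Now split $Z$ by Lemma~\ref{lem:rest}, and put the part of load at most $g$ into the reserve bin. This preserves (R1) by the definition of $\kappa_{i^*}$, and (R2) because $\lambda_{i^*}$ is constant on $G$. We obtain a completion of cost at most \eqref{eq:dp}.

It remains to bound \eqref{eq:dp} when a witness of cost $B$ exists. From each bin $i$ of the witness, remove an inclusion-minimal set of inner jobs that brings the load down to at most $\kappa_i$. Such a set exists by (W1). By minimality, each removed job is active at a time when the load of the removed set equals the excess over $\kappa_i$, which is at most $\delta g$ by (W2). By Proposition~\ref{prop:basic}(ii) the removed set has load at most $2\delta g$. So the volume removed from all bins is at most $2N\delta\ell(G)$.

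Next, replace the assignment of each class by the candidate from Claim~\ref{clm:clique}. No load increases. To check (R2), consider a job of class $(k,p)$ that is now in bin $i$. Its interval is covered by jobs of this class that were in bin $i$ before. These all contain $p$, so $\lambda_i$ is nondecreasing on their union.

Lengths within a class differ by a factor less than two, and the inner jobs have volume at most $3N\ell(G)$ by (W2). Therefore
\[
\vol(Z)\le\delta\ell(G)+2\cdot2N\delta\ell(G)+\delta\cdot3N\ell(G)\le8N\delta\ell(G),
\]
and \eqref{eq:dp} is at most $B+\eps\ell(G)$.
\end{proof}

\paragraph{The algorithm.} Section~\ref{sec:list} constructs a family $\mathcal K$ of polynomially many cuts. It includes every cut that uses at most one bin for its jobs. Form a directed acyclic graph on $\mathcal K$. A cut in slot $s$ has weight $\ell(s)\sum_i\lambda_i$. There is an arc to a later cut if the two agree on their common jobs and Lemma~\ref{lem:fill} returns a completion; the weight of the arc is the cost of the completion. We compute a shortest path from the first slot to the last. The cuts and completions on this path form a relaxed schedule of some jobs and an ordinary schedule of the others. By Lemma~\ref{lem:relaxed}, we obtain a schedule whose cost is at most the weight of the path. If there is no path, we give each job its own machine.

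\subsection{Leaders and Deputies}\label{sec:leaders}
For the analysis, fix a \emph{reference} schedule of cost $C$ with $m(t)\le M$. By splitting machines, we may assume that each is busy in a single interval, its \emph{period}. Order the machines by opening time, breaking ties arbitrarily. The \emph{leader} at time $t$ is the first busy machine in this order. A machine that ever leads does so on a final part of its period, its \emph{leading interval}. The leading intervals partition the times at which some job is active.

Let $X$ be a leader with leading interval $Q$. The \emph{trace} of another machine is the intersection of its period with $Q$. Suppose that some machines with nonempty trace close strictly after $X$, and let $X'$ be the first of them in the order. Then $X'$ is the next leader, and its trace contains the traces of all the others. Hence the set $\{t\in Q:m(t)\ge2\}$ is covered by the traces of $X'$, if it exists, and of the machines other than $X$ that close no later than $X$. Choose an inclusion-minimal subcover, and call its machines the \emph{deputies} of $X$.

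Order the deputies from left to right. By minimality, both endpoints of their traces strictly increase. We have the following properties.
\begin{enumerate}[label=(D\arabic*)]
\item The traces of two nonconsecutive deputies of $X$ are disjoint.
\item Every deputy of $X$ except possibly the first opens inside $Q$.
\item A deputy of $X$ either closes no later than $X$ and never leads, or it is the last deputy of $X$ and the next leader. No machine is a deputy of two leaders.
\end{enumerate}
Number all \emph{pairs} (leader, deputy) consecutively, going through the leaders in order and through the deputies of each leader from left to right. Since a leader precedes its deputies in the order of machines, (D3) shows that the pairs form a forest.

We define three \emph{plans}. Each consists of a relaxed schedule, a sequence of cuts taken from it, and a reserve bin for every stretch between consecutive cuts.

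\paragraph{Plans 0 and 1.} For $\sigma\in\{0,1\}$, \emph{join} the two machines of every pair whose number has parity $\sigma$. The resulting connected components are called \emph{groups}. The periods of the machines of a group together form an interval, the period of the group. The level of a group at time $t$ is $2$ if it contains the leader at $t$. Otherwise it is the number of its machines that are busy at $t$.

\begin{claim}\label{clm:groups}
At most two machines of a group are busy at any time, and the level of a group is nondecreasing on its period.
\end{claim}
\begin{proof}
A group without a leader is a single machine. Any other group consists of consecutive leaders $X_1,\dots,X_h$ and their joined deputies, where $X_{j+1}$ is the last deputy of $X_j$. Their leading intervals $Q_1,\dots,Q_h$ are contiguous, and by (D3) the period of the group ends with $Q_h$.

For $j\ge2$, the first pair of $X_j$ immediately follows the joined pair $(X_{j-1},X_j)$, so it is not joined. By (D2), the joined deputies of $X_j$ open inside $Q_j$. Consequently, for every $j\ge1$, the only machines of the group that can be busy in $Q_j$ are $X_j$ and its joined deputies. By (D1), at most one of these deputies is busy at a time. The level is $2$ throughout $Q_1\cup\dots\cup Q_h$.

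Before $Q_1$, only $X_1$ and its first deputy can be busy. Once open, they stay busy until $Q_1$ begins, so the level does not decrease there either.
\end{proof}

At most $M$ groups are busy at any time. By Proposition~\ref{prop:basic}(iii), we can map the groups to bins $1,\dots,M$ so that groups in the same bin have disjoint periods. A bin inherits the jobs and levels of its groups, and has level $0$ at other times. By Claim~\ref{clm:groups}, this is a relaxed schedule. We place cuts of two kinds.
\begin{itemize}[leftmargin=*]
\item Every slot in which at most one group is busy is a \emph{solid} cut.
\item Let $(X,D)$ be an unjoined pair such that, in some slot, $X$ and $D$ are the only busy machines. The first and the last such slot, which may coincide, are the \emph{split} cuts of the pair. The time between them is its \emph{middle}.
\end{itemize}
The machines of an unjoined pair lie in different groups, because the pairs form a forest. Every cut has $m(t)\le2$, so a middle contains no cut.

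In the middle of $(X,D)$, the machine $X$ leads and is the only busy machine of its group. Indeed, another deputy of $X$ that is busy there would lie strictly between the two split cuts, so its trace would be contained in that of $D$. We therefore take the bin of $X$ as the reserve for the middle. In every other stretch we give the empty bin $N$ level $1$ and take it as the reserve. Bin $N$ has level $0$ at all other times.

\paragraph{Plan 2.} Map the machines themselves to bins $1,\dots,M$, with level $1$ on their periods. Every slot with $m(t)\le1$ is a cut. In every stretch, bin $N$ has level $1$ and is the reserve.

\medskip
In all three plans, the restriction to each stretch is a witness, and (W2) holds even without the term $\delta g$.

\begin{claim}\label{clm:average}
One of the three plans has cost at most $7C/5$.
\end{claim}
\begin{proof}
Fix a time $t$ and write $m=m(t)$. If $m=0$, all levels are $0$. Otherwise, the total level in plan $\sigma\in\{0,1\}$ is $m$, plus $1$ if the leader is the only busy machine of its group, plus the level of bin $N$.

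If $m\ge2$, some deputy of the leader is busy, and it is joined to the leader in one of the plans $0$ and $1$. If $m\le2$, then $t$ lies in a cut or in a middle, so bin $N$ has level $0$ in both. This gives the following upper bounds on the total level.
\[
\begin{array}{l|ccc}
 & m=1 & m=2 & m\ge3\\\hline
\text{average of plans 0 and 1} & 2 & 5/2 & m+3/2\\
\text{plan 2} & 1 & 3 & m+1\\\hline
\frac25\cdot\text{first row}+\frac35\cdot\text{second row} & 7/5 & 14/5 & m+6/5
\end{array}
\]
Each entry of the last row is at most $7m/5$. The claim follows by integrating over $t$.
\end{proof}

\subsection{Listing the Cuts}\label{sec:list}
Solid cuts and the cuts of plan 2 use at most one bin for their jobs, so they belong to $\mathcal K$. A split cut divides its jobs between two bins, and there are exponentially many ways to do so. We replace the true division by one that can be computed.

\begin{lemma}\label{lem:list}
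The family $\mathcal K$ can be computed in polynomial time so that the following holds. In each of the plans $0$ and $1$, jobs can be reassigned, without changing any level, so that all cuts of the plan belong to $\mathcal K$ and its restriction to each stretch is still a witness.
\end{lemma}
\begin{proof}
Fix one of the two plans, and call a job pinned if it is active in any of its cuts. The \emph{window} $W$ of an unjoined pair $(X,D)$ is the intersection of the periods of $X$ and $D$. We first observe:
\begin{equation}\label{eq:windows}
\text{two unjoined pairs that share a machine have disjoint windows.}
\end{equation}
Such pairs are not consecutive in the numbering. If they have the same leader, \eqref{eq:windows} follows from (D1) and (D2). Otherwise they are $(X,X')$ and $(X',D)$, where $D$ is not the first deputy of $X'$. Then by (D2), $D$ opens only once $X$ has closed.

\medskip\noindent\emph{The system of a pair.} Let $(X,D)$ have split cuts $s\le s'$. Let $s^-$ be the cut preceding $s$, and $s^+$ the cut following $s'$. The window $W$ contains no cuts other than $s$ and $s'$, so it lies strictly between $s^-$ and $s^+$. Let $F$ be the set of jobs that are active in $s$ or $s'$ and are contained in $W$. We call them the \emph{free} jobs of the pair. They are active in no other cut. Every other job active in $s$ or $s'$ is contained in the period of exactly one of $X$ and $D$, so the two periods determine its machine.

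Let $Y\in\{X,D\}$. Call $t\in W$ \emph{shared} for $Y$ if $t$ lies in a stretch that has, at one end, a solid cut in which the group of $Y$ is busy. Let $\lambda_Y$ be the level of this group. Using the reference assignment, define
\[
\rho_Y(t)=\begin{cases}
g\lambda_Y(t)-\#\{\text{pinned jobs outside $F$ active at $t$ in the group of $Y$}\}&\text{if $t$ is shared},\\
g-\#\{\text{pinned jobs outside $F$ active at $t$ on the machine $Y$}\}&\text{otherwise.}
\end{cases}
\]
Let $S^*\subseteq F$ be the free jobs on $D$. Since $|S^*|\le2g$, the function $\load(S^*,\cdot)$ has total variation at most $4g$. Define a step function $h$ that starts at $0$ and is reset to $\load(S^*,t)$ whenever the two differ by more than $\delta g/4$. It has at most $16/\delta$ steps. Then $S=S^*$ satisfies, for all $t\in W$,
\begin{equation}\label{eq:system}
\load(S,t)\le\rho_D(t),\qquad\load(F\setminus S,t)\le\rho_X(t),\qquad|\load(S,t)-h(t)|\le\delta g/4 .
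\end{equation}
These are upper and lower bounds on $\load(S,t)$ in each slot, which we may round to integers. The slot--job incidence matrix has consecutive ones in each column, so it is totally unimodular \cite{Schrijver}. Thus, given the system, linear programming finds a solution $S\subseteq F$ in polynomial time.

\medskip\noindent\emph{There are polynomially many systems.} We claim that \eqref{eq:system} is determined by $h$ and the following data: the slots $s^-,s,s',s^+$; the periods of the at most two machines busy in each of them; which of these machines coincide or share a group; and the functions $\lambda_X,\lambda_D$, which have at most three steps each.

The data clearly determine $F$, the kinds of the four cuts, and the shared times. Consider a pinned job $r\notin F$ that is active at $t\in W$. We must decide whether it is counted in $\rho_Y(t)$. If $r$ is active in $s$ or $s'$, its machine is known. Otherwise $t$ lies in the stretch next to $s^-$ or $s^+$, and $r$ is active in that cut.
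\begin{itemize}[leftmargin=*]
\item If that cut is solid, the group of $r$ is known. If it is the group of $Y$, then $t$ is shared and $r$ is counted. If not, $r$ is not counted.
\item If that cut is split, then $t$ is not shared. If $r$ is not free for the pair of that cut, its machine is known. If it is free, then $t$ lies in the window of that pair. By \eqref{eq:windows} that pair does not contain $Y$, so $r$ is not counted.
\end{itemize}

There are $n^{O(1/\delta)}$ possibilities for $h$ and the data. For each, we solve the system by a fixed deterministic method. A solution $S$ divides the jobs active in $s$ and in $s'$ between $X$ and $D$. We add the resulting cuts to $\mathcal K$, for all choices of bins and levels that satisfy (R1).

\medskip\noindent\emph{Reassigning the jobs.} For all pairs with split cuts simultaneously, put the computed set $S$ on $D$ and $F\setminus S$ on $X$. Each job remains inside the period of its machine, so (R2) is preserved. By \eqref{eq:windows} and \eqref{eq:system}, the load of a machine changes only within its period, and by at most $\delta g/2$. By Claim~\ref{clm:groups}, the load of a bin changes by at most $\delta g$. This gives (W2).

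Finally, fix a group and a time $t$, and consider the pinned jobs of the group. Suppose first that $t$ lies in a stretch next to a solid cut in which this group is busy. The free jobs active at $t$ then belong to at most one pair, and at most one machine $Y$ of this pair is in the group. If there is no such $Y$, the pinned load of the group at $t$ is unchanged. Otherwise $t$ is shared for $Y$, and \eqref{eq:system} bounds the pinned load by $g\lambda_Y(t)$.

In all other cases, consider each busy machine $Y$ of the group separately. By \eqref{eq:windows}, at most one pair affects its load at $t$, and $t$ is not shared for $Y$. So $Y$ has at most $g$ pinned jobs active at $t$. The pinned load of the group is therefore at most $g$ times its level. In a middle, the reserve bin has only one busy machine, so its pinned load is at most $g$. This proves (W1) in every stretch and (R1) in every cut.
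\end{proof}

By Claim~\ref{clm:average} and Lemma~\ref{lem:list}, some plan of cost at most $7C/5$ has all its cuts in $\mathcal K$ and a witness in every stretch. Empty slots are cuts, so the total length of the stretches is at most the span, which is at most $C$. By Lemma~\ref{lem:fill}, these cuts form a path of weight at most $(7/5+\eps)C$. This proves Theorem~\ref{thm:few}.

\section{Lower Bound on the Approximation Ratio}\label{sec:hard}
Our second main result shows that the constant in Theorem~\ref{thm:main} is optimal.

\begin{theorem}\label{thm:hard}
For every $\eps>0$, it is NP-hard to approximate the busy time problem within a factor of $7/5-\eps$.
\end{theorem}

A set of vertices in a hypergraph is a \emph{vertex cover} if it meets every edge, and is \emph{independent} if it contains no edge. We use the following result of Dinur, Guruswami, Khot, and Regev.

\begin{theorem}[\cite{DGKR}]\label{thm:dgkr}
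Fix an integer $u\ge3$ and $\gamma>0$. Given a $u$-uniform hypergraph with positive rational vertex weights summing to $1$, it is NP-hard to distinguish whether it has a vertex cover of weight at most $1/(u-1)+\gamma$, or every independent set has weight at most $\gamma$.
\end{theorem}

Fix an integer $P\ge3$ and let $\eta=1/P$. Taking $u$ large and $\gamma$ small, it is NP-hard to distinguish weighted hypergraphs $(V,E,w)$ that have a vertex cover of weight at most $\eta$ from those whose independent sets all have weight at most $\eta$.

\paragraph{The instance.} Let $k=P|E|$, $g=2Pk+1$, and $T=3P$. Divide $[0,T)$ into $P$ \emph{rounds} of length $3$. A round consists of a \emph{gap}, a \emph{first zone}, and a \emph{second zone}, in this order, each of length $1$. Divide each zone into one \emph{block} of length $w(v)$ for each $v\in V$. Divide the block of $v$ into $P$ equal \emph{cells} $(v,1),\dots,(v,P)$.

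There is one \emph{universal} job with interval $[0,T)$. Each zone $[z,z+1)$ has the following jobs.
\begin{itemize}[leftmargin=*]
\item There are $g-k-1$ \emph{ballast} jobs. Their interval is $[z,z+1)$ for a first zone, and $[z-\eta,z+1)$ for a second zone.
\item For each block there is one \emph{filler} job, whose interval is the block.
\item For each edge $f\in E$ and each $j\in\{1,\dots,P\}$ there are two \emph{tracks}. For each $v\in f$, choose times $\alpha_{f,j,v}<\beta_{f,j,v}$ in the interior of cell $(v,j)$, so that all intervals $[\alpha_{f,j,v},\beta_{f,j,v}]$ are pairwise disjoint. The \emph{incoming} track is the interval $[0,z+1)$, broken into jobs at the times $\alpha_{f,j,v}$. The \emph{outgoing} track is $[z,T)$, broken into jobs at the times $\beta_{f,j,v}$.
\end{itemize}
The first job of an incoming track is a \emph{past} job, and the last job of an outgoing track is a \emph{future} job. The instance has polynomial size.

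The tracks of a zone contribute load $2k$ inside the zone and $k$ elsewhere. So the total load is $g$ in a gap. It is exactly $2g$ in a zone, except in the final $\eta$ time units of a first zone. We call this final part the \emph{junction} of the round; there the load exceeds $2g$.

\begin{claim}\label{clm:yes}
If there is a vertex cover $U$ of weight at most $\eta$, then $\opt\le(5+3\eta)P$.
\end{claim}
\begin{proof}
Put the universal job on a machine $A$. For each zone, put its ballast on a new machine $B$. Fillers of vertices outside $U$ also go on $B$, and the other fillers get machines of their own. For each $(f,j)$, pick $v\in f\cap U$. The jobs of the incoming track before $\alpha_{f,j,v}$, and those of the outgoing track after $\beta_{f,j,v}$, go on $A$. The other jobs of the two tracks go on $B$.

Each of the $2Pk$ pairs of tracks contributes load at most $1$ to $A$, so $A$ is feasible. A pair contributes load at most $1$ to $B$, except in $[\alpha_{f,j,v},\beta_{f,j,v})$, where it contributes $2$. These exceptional intervals are disjoint, and they lie in blocks whose filler is not on $B$. So $B$ is feasible. Per round, $A$ costs $3$, the two machines $B$ cost $2+\eta$, and the separate fillers cost at most $2\eta$.
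\end{proof}

\begin{claim}\label{clm:no}
If every independent set has weight at most $\eta$, then $\opt\ge(7-6\eta)(P-2)$.
\end{claim}
\begin{proof}
Fix a schedule, and let $A$ be the machine of the universal job. At least two machines are busy throughout each zone. Call a time in a zone \emph{thin} if exactly two are busy.

Let $t_L$ be the latest end of a past job that is not on $A$, or $0$ if there is none. Let $t_R$ be the earliest start of a future job that is not on $A$, or $T$ if there is none. All but at most two rounds contain neither $t_L$ nor $t_R$ in their interior. We show that each such round costs at least $7-6\eta$.

\medskip\noindent\emph{Case 1: the round lies before $t_L$ or after $t_R$.} Then some machine $A'\ne A$ is busy throughout the round. Suppose that both zones contain a thin time. Then every job that covers one of the two zones is on $A$ or $A'$. This includes the universal job, $(2P-2)k$ past and future jobs of other zones, and the ballast of both zones. All these jobs are active in the junction. Their number is $3g-4k-2>2g$, a contradiction. Hence at least three machines are busy throughout one of the zones, and the round costs at least $2+2+3=7$.

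\medskip\noindent\emph{Case 2: the round lies after $t_L$ and before $t_R$.} Fix one of its zones $[z,z+1)$. The past jobs of this and all later zones are on $A$. So are the future jobs of this and all earlier zones. At time $z$, the universal job and the active past and future jobs already number $g$. Hence no ballast job of the zone is on $A$, and neither is the first job of any of its outgoing tracks. Let $B$ be the machine of one of its ballast jobs. At each thin time of the zone, the busy machines are exactly $A$ and $B$.

Call a cell \emph{frozen} if both an earlier cell and a later cell of the same block contain thin times. The junction has no thin time and ends its zone, so frozen cells are disjoint from it. Let $t$ lie in a frozen cell. A track is broken at most once in each block. Therefore every job active at $t$ covers the part of the block before $t$ or the part after $t$. It is thus active at a thin time, and so it is on $A$ or $B$. As the load is $2g$, both machines are full throughout the cell. When a track is broken inside the cell, no other job starts or ends, so its next job must use the same machine as its previous job.

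Fix $j$, and suppose that an edge $f$ has the cell $(v,j)$ frozen for every $v\in f$. Then the whole outgoing track of $(f,j)$ is on one machine. This is impossible, since its last job is on $A$ and its first job is not. Hence $\{v:(v,j)\text{ is frozen}\}$ is independent, and it has weight at most $\eta$. Summing over $j$, the frozen cells have total length at most $\eta$.

In each block, at most two cells contain a thin time without being frozen. The thin times of the zone therefore have total length at most $\eta+2/P=3\eta$. So the round costs at least $1+2(3-3\eta)=7-6\eta$.
\end{proof}

By Claims~\ref{clm:yes} and~\ref{clm:no}, it is NP-hard to achieve any ratio below
\[
\frac{(7-6\eta)(1-2\eta)}{5+3\eta}.
\]
This tends to $7/5$ as $P\to\infty$, which proves Theorem~\ref{thm:hard}.

\section{Concluding Remarks}\label{sec:conclusion}
We showed that, unless $\mathrm P=\mathrm{NP}$, the infimum of the polynomial-time approximation ratios for busy time scheduling of interval jobs is $7/5$. The two bounds reflect the same trade-off. A schedule can keep a second machine beside the leader, as in plans 0 and 1 and in Case 1 of Claim~\ref{clm:no}. Alternatively, it can add a spare machine whenever two are busy, as in plan 2 and in Case 2. On the instance of Section~\ref{sec:hard}, both options cost about $7$ per round, while a small vertex cover allows a cost of about $5$.

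Our results do not decide whether the ratio $7/5$ itself can be attained. Also, the exponent of our running time grows rapidly with $1/\eps$, so a fast algorithm with ratio below $2$ would be of practical interest.

\begin{thebibliography}{99}
\bibitem{AB} M. Alicherry and R. Bhatia. Line system design and a generalized coloring problem. In \emph{ESA}, 2003.
\bibitem{AV} Y. Azar and D. Vainstein. Tight bounds for clairvoyant dynamic bin packing. In \emph{SPAA}, 2017.
\bibitem{BCES} N. Bansal, A. Chakrabarti, A. Epstein, and B. Schieber. A quasi-PTAS for unsplittable flow on line graphs. In \emph{STOC}, 2006.
\bibitem{Batra} J. Batra, N. Garg, A. Kumar, T. M\"omke, and A. Wiese. New approximation schemes for unsplittable flow on a path. In \emph{SODA}, 2015.
\bibitem{Buchbinder} N. Buchbinder, Y. Fairstein, K. Mellou, I. Menache, and J. Naor. Online virtual machine allocation with predictions. arXiv:2011.06250, 2020.
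\bibitem{CKM} J. Chang, S. Khuller, and K. Mukherjee. LP rounding and combinatorial algorithms for minimizing active and busy time. In \emph{SPAA}, 2014. arXiv:1610.08154.
\bibitem{Chen} C.-Y. Chen. Minimizing total busy time with bounded parallelism: A PTAS for fixed parallelism and a fast $3/2$-approximation for parallelism two. arXiv:2611.32048, 2026.
\bibitem{DGKR} I. Dinur, V. Guruswami, S. Khot, and O. Regev. A new multilayered PCP and the hardness of hypergraph vertex cover. \emph{SIAM Journal on Computing}, 34(5), 2005.
\bibitem{FL} W. Fernandez de la Vega and G. S. Lueker. Bin packing can be solved within $1+\eps$ in linear time. \emph{Combinatorica}, 1(4), 1981.
\bibitem{Flammini} M. Flammini, G. Monaco, L. Moscardelli, H. Shachnai, M. Shalom, T. Tamir, and S. Zaks. Minimizing total busy time in parallel scheduling with application to optical networks. \emph{Theoretical Computer Science}, 411, 2010.
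\bibitem{HM} D. S. Hochbaum and W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. \emph{Journal of the ACM}, 32(1), 1985.
\bibitem{KSST} R. Khandekar, B. Schieber, H. Shachnai, and T. Tamir. Real-time scheduling to minimize machine busy times. \emph{Journal of Scheduling}, 18(6), 2015.
\bibitem{KR} V. Kumar and A. Rudra. Approximation algorithms for wavelength assignment. In \emph{FSTTCS}, 2005.
\bibitem{LTC} Y. Li, X. Tang, and W. Cai. On dynamic bin packing for resource allocation in the cloud. In \emph{SPAA}, 2014.
\bibitem{LKT} M. Liu, S. Khuller, and X. Tang. Online span minimization for flexible uniform jobs. arXiv:2606.06681, 2026.
\bibitem{Mertzios} G. B. Mertzios, M. Shalom, A. Voloshin, P. W. H. Wong, and S. Zaks. Optimizing busy time on parallel machines. \emph{Theoretical Computer Science}, 562, 2015.
\bibitem{MAMR} A. Murhekar, D. Arbour, T. Mai, and A. Rao. Dynamic vector bin packing for online resource allocation in the cloud. arXiv:2304.08648, 2023.
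\bibitem{RT} R. Ren and X. Tang. Clairvoyant dynamic bin packing for job scheduling with minimum server usage time. In \emph{SPAA}, 2016.
\bibitem{RTLC} R. Ren, X. Tang, Y. Li, and W. Cai. Competitiveness of dynamic bin packing for online cloud server allocation. \emph{IEEE/ACM Transactions on Networking}, 25(3), 2017.
\bibitem{Schrijver} A. Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.
\bibitem{WZ} P. Winkler and L. Zhang. Wavelength assignment and generalized interval graph coloring. In \emph{SODA}, 2003.
\end{thebibliography}

\appendix
\section{Missing Proofs}
\subsection{Proof of Proposition~\ref{prop:basic}}\label{app:basic}
For (i), take the nearest slot of $E$ at or before $t$ and the nearest one at or after $t$, when they exist. An interval that contains $t$ and a slot of $E$ contains one of these. Part (ii) follows by letting $E$ be the set of slots in which at most $x$ jobs of $S$ are active. For (iii), process the intervals by left endpoint, and add each to a family in which it meets no earlier interval. At most $h-1$ families are excluded at each step. For jobs of load at most $hg$, put $g$ of the $hg$ families on each machine. \qed

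\subsection{Proof of Claim~\ref{clm:clique}}\label{app:clique}
Let $p$ be the common time and let $k=\lceil12N/\delta\rceil$. If $|S|<k^3$, list all partial assignments. Otherwise let $w=\lceil|S|/k\rceil$ and $u=\lceil|S|/k^3\rceil$.

Order $S$ by increasing arrival time, and divide this order into $k$ runs of at most $w$ jobs. Do the same for the order by decreasing departure time. Intersecting the runs of the two orders divides $S$ into at most $k^2$ \emph{parts}.

A candidate is specified by a multiple of $u$ for each part and each bin, such that the numbers for a part sum to at most its size. We give each bin the specified number of jobs from each part, in an arbitrary fixed way. We then \emph{trim} each bin by removing its first $w$ jobs in each of the two orders, or all its jobs if it has fewer. There are at most $(k^3+1)^{Nk^2}$ candidates.

Given $\phi$, round the number of jobs that it assigns from each part to each bin down to a multiple of $u$, and take the corresponding candidate. The number of additional jobs left out is at most
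\[
Nk^2u+2Nw\le\frac{2N|S|}{k}+\frac{4N|S|}{k}\le\frac{\delta|S|}{2}.
\]
Fix a bin and a time $t\le p$. The jobs of $S$ active at $t$ form a prefix of the first order, which consists of complete runs and a piece of one more run. From each complete run, the bin receives no more jobs than under $\phi$. So before trimming, its load at $t$ exceeds its load under $\phi$ by at most $w$. Trimming removes either at least $w$ of its jobs active at $t$, or all of them. Hence its final load at $t$ is at most its load under $\phi$. For $t>p$, the same argument applies to the second order. \qed

\end{document}
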